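# Level lines of the spectrally truncated Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schramm and Sheffield proved that the zero level line of the discrete Gaussian free field converges to $\mathrm{SLE}_4$. We consider the smooth field obtained from the continuum free field by discarding all Dirichlet eigenfunctions above a given frequency. We prove that, with boundary values $\pm\sqrt{\pi/8}$, its zero level line converges in probability to $\mathrm{SLE}_4$ in the Hausdorff metric. This holds in every Jordan domain that is polygonal near the two endpoints, and answers Problem 2.4 of Schramm's ICM list for these domains. The proof uses no Markov property of the truncated field.

## 1. Introduction

Let $D$ be a bounded planar domain. The *Gaussian free field* or GFF on $D$ is a random series in the Dirichlet eigenfunctions of $D$, with independent Gaussian coefficients. It is a distribution and not a function, but it has level lines. In [18] Schramm and Sheffield proved that the zero level line of the discrete GFF, with suitable boundary values, converges to $\mathrm{SLE}_4$. In [19] they showed that the limit is determined by the continuum field. Miller [11] extended the convergence to Ginzburg–Landau lattice fields. For fields on metric graphs, see [3] and the recent paper [8]. In all of these works the approximating field has a spatial Markov property.

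This paper concerns another approximation, the partial sums of the series. Problem 2.4 in Schramm's list [17] asks whether their zero level line converges to $\mathrm{SLE}_4$ for an appropriate choice of boundary values. To our knowledge this has not been proved in any domain. A partial sum is real analytic, so its values on an open set determine it everywhere. In particular, the height gap lemma of [18], which describes the conditional law of the field given an explored level line, is not available.

Theorem 1.1 gives a positive answer, in the Hausdorff metric, for all polygons. More generally, it allows an arbitrary Jordan boundary away from the two endpoints. Most of the work goes into Lemma 1.2, which replaces the height gap lemma and holds in every simply connected domain.

### 1.1. Definitions and notation

We write $\mathbb H$ for the upper half-plane and $B(z,r)$ for the closed disc. A set *joins* $A$ to $A'$ if it has a connected subset meeting both. It *crosses* an annulus or a rectangle if its part in that region joins the two boundary circles, or two specified opposite sides. The constants $c,C>0$ may change from line to line. Throughout, $\lambda=\sqrt{\pi/8}$.

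**The free field.** The GFF $h$ on a domain $U$ is the centered Gaussian distribution with covariance $(-\Delta)^{-1}$, with Dirichlet boundary conditions. For bounded $U$, let $e_j$ be orthonormal eigenfunctions, with $-\Delta e_j=\mu_j^2e_j$. Then $h=\sum_j\xi_je_j/\mu_j$, where the $\xi_j$ are independent standard Gaussians. Define
$$\Pi_\Lambda h=\sum_{\mu_j\le\Lambda}\xi_je_j/\mu_j .$$

**The interface.** Let $D$ be a bounded Jordan domain. Let $z_0,z_1\in\partial D$ split the boundary into two arcs $\partial_-$ and $\partial_+$, and let $u$ be the bounded harmonic function equal to $\pm\lambda$ on $\partial_\pm$. The set
$$\{z\in D:\Pi_\Lambda h(z)+u(z)=0\}\cup\{z_0,z_1\}$$
is compact and separates $\partial_-$ from $\partial_+$. So one of its components contains both $z_0$ and $z_1$. This component is the *interface* $\Gamma_\Lambda$. We say that $D$ is *polygonal near* $z_i$ if, in a neighborhood of $z_i$, the boundary consists of two line segments.

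**Local smoothing.** Fix a positive even Schwartz function $\vartheta$ on $\mathbb R$, decreasing on $[0,\infty)$, with Fourier transform supported in $[-1,1]$. For example, take $\vartheta(s)=\int_{|s|}^\infty t\,\omega(t)\,dt$, where $\omega\ge0$ is a nonzero even Schwartz function with such a transform. Let
$$\chi_\Lambda(\mu)=c_\Lambda\int_{-\Lambda}^{\Lambda}\vartheta\big((\mu-t)/\sqrt\Lambda\big)\,dt,$$
where $c_\Lambda$ is chosen so that $\chi_\Lambda(0)=1$. This function is positive and decreasing on $[0,\infty)$.

Let $S_\Lambda$ be the Fourier multiplier $\chi_\Lambda(|\xi|)$ in the plane. By finite propagation speed for the wave equation, $S_\Lambda$ is convolution with a smooth radial kernel of integral one, supported in $B(0,\Lambda^{-1/2})$. Thus $S_\Lambda h$ is defined on any compact subset of $U$ once $\Lambda$ is large. Near a straight piece of the boundary we define it using the odd reflection of $h$.

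The operator $S_\Lambda$ fixes harmonic functions. If $g$ is locally in the Sobolev space $H^{5/4}$, then $S_\Lambda g\to g$ locally uniformly, because cutoffs of $g$ have integrable Fourier transforms.

### 1.2. Main results

Let $\gamma$ be the zero level line of $h+u$ constructed in [19]. It is a function of $h$, and its law is chordal $\mathrm{SLE}_4$ in $D$ from $z_0$ to $z_1$.

**Theorem 1.1.** *Let $D$ be a bounded Jordan domain that is polygonal near $z_0$ and $z_1$. As $\Lambda\to\infty$, the interface $\Gamma_\Lambda$ converges to $\gamma$ in probability, in the Hausdorff metric.*

Theorem 1.1 is proved in Section 6. It rests on the next lemma, proved in Section 5.

**Lemma 1.2.** *Let $h$ be a GFF on a simply connected domain $U\ne\mathbb C$. For every compact $K\subset U$ and every $\alpha>0$, there are $\eta>0$ and a compact neighborhood $K'\subset U$ of $K$ such that*
$$\limsup_{\Lambda\to\infty}\mathbb P\big[\,K'\cap\{S_\Lambda h\ge\lambda-\eta\}\text{ joins }K\text{ to }\partial K'\,\big]\le\alpha .$$

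Theorem 1.1 has two limitations. We do not prove convergence in the stronger metric on curves modulo parametrization. Also, the hypothesis on $D$ excludes, for example, the disc. This hypothesis is used only to prevent $\Gamma_\Lambda$ from running along $\partial D$ at a vanishing distance.

We now outline the proof of Lemma 1.2. We first prove it with $\lambda$ replaced by a large height $b$. This uses Russo–Seymour–Welsh estimates and the OSSS inequality [14], applied simultaneously to all scales of the field. OSSS was applied to smooth Gaussian fields by Muirhead and Vanneuville [13], and we study crossing heights as Lipschitz functions of the field, as in [12].

We then lower $b$ in small steps. Suppose the statement is known at height $b>\lambda$. Then a superlevel set can approach a boundary point only if a continuum level line does, and an approach to distance $r$ has probability of order $r$. This just fails to survive a union bound along the boundary. We gain an additional factor from the symmetry $h\mapsto-h$ and planar duality: at each scale, there is a positive chance that the continuum line passes through a gap that is closed for the smoothed field. A finite-size criterion turns this gain into the statement at a slightly smaller height.

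The closed gaps are in the spirit of the enhancements of Aizenman and Grimmett [1]. The strategy of improving a comparison constant by local events at many scales is used by Gwynne and Miller [7] for Liouville quantum gravity metrics.

## 2. Preliminaries

### 2.1. Localizing the cutoff

**Lemma 2.1.** *Let $U$ be a bounded Jordan domain or $\mathbb H$. Let $K\subset\overline U$ be compact, and assume that $\partial U$ is straight near each point of $K\cap\partial U$. Suppose that for every $N$,*
$$|m_\Lambda(\mu)|\le C_N\big(1+|\mu-\Lambda|/\sqrt\Lambda\big)^{-N},\qquad\mu\ge0. \tag{2.1}$$
*Then $\sup_K|m_\Lambda(\sqrt{-\Delta})h|\to0$ in probability, uniformly over such $m_\Lambda$. In particular, for bounded $U$, $\sup_K|\Pi_\Lambda h-S_\Lambda h|\to0$ in probability.*

*Proof.* Let $F$ be even, with Fourier transform supported in $[-\Lambda^{-1/2},\Lambda^{-1/2}]$. By finite propagation speed, the kernel of $F(\sqrt{-\Delta})$ near $K$ is the whole-plane kernel, minus its mirror image near the boundary. This identifies $\chi_\Lambda(\sqrt{-\Delta})h$ with $S_\Lambda h$ on $K$. Since $\mathbf 1_{[0,\Lambda]}-\chi_\Lambda$ satisfies (2.1), it is enough to prove the first assertion.

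Take $F(t)=\vartheta((t-\mu)/\sqrt\Lambda)+\vartheta((t+\mu)/\sqrt\Lambda)$. For $z$ near $K$ we get
$$\sum_{|\mu_j-\mu|\le\sqrt\Lambda}e_j(z)^2\le C\sqrt\Lambda\,(\mu+\sqrt\Lambda).$$
The same bound holds for $|\nabla e_j(z)|^2$, with an additional factor $(\mu+\sqrt\Lambda)^2$. Summing over windows, the field $E=m_\Lambda(\sqrt{-\Delta})h$ satisfies
$$\mathbb E\,E(z)^2\le C\Lambda^{-1/2},\qquad\mathbb E|\nabla E(z)|^2\le C\Lambda^2 .$$
In $\mathbb H$ these bounds follow directly from the Fourier representation. Now apply $\|E\|_\infty\le C\|E\|_p^{1-2/p}\|E\|_{W^{1,p}}^{2/p}$, with $p$ large, on finitely many discs and half-discs covering $K$. ∎

### 2.2. Gaussian inequalities

If $g\in H^1_0(U)$, the Cameron–Martin formula shows that the laws of $h$ and $h+g$ are within $\|\nabla g\|_2$ in total variation, and that
$$\mathbb P[h+g\in A]\le e^{\|\nabla g\|_2^2/2}\,\mathbb P[h\in A]^{1/2}. \tag{2.2}$$

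We also use *association* in the following form. If $X,Y$ are jointly Gaussian vectors and $\operatorname{Cov}(X_i,Y_j)\ge0$ for all $i,j$, then bounded increasing functions of $X$ and of $Y$ are nonnegatively correlated. Pitt's interpolation proof [15] gives this, since only the cross-covariances appear in it. It extends to crossing events of continuous fields by discretization.

**Lemma 2.2.** *Let $h$ be a GFF on $\mathbb H$. Let $A_1,\dots,A_n$ be events determined by $h$ on disjoint half-annuli with a common center in $\mathbb R$. Suppose that each gap between them has ratio of radii at least $e^g$, where $g\ge1$. Then*
$$\mathbb P\Big[\bigcap_iA_i\Big]\le\prod_i\mathbb P[A_i]^{1/p},\qquad p=1+C/g^2 .$$

*Proof.* Use logarithmic coordinates $(t,\theta)\in\mathbb R\times(0,\pi)$. Choose functions $\zeta_i(t)$, with $\zeta_i=1$ on the $i$th half-annulus, such that $\sum\zeta_i^2=1$ and $\sum(\zeta_i')^2\le C/g^2$. For $w\in H^1_0$, the Poincaré inequality in $\theta$ gives
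$$\sum_i\|\nabla(\zeta_iw)\|_2^2=\|\nabla w\|_2^2+\int w^2\sum_i(\zeta_i')^2\le p\|\nabla w\|_2^2 .$$
Let $\rho_i$ be a test function supported in the $i$th half-annulus. Then $(w,\rho_i)=(\zeta_iw,\rho_i)$, so duality and Cauchy–Schwarz give
$$\operatorname{Var}\sum_i(h,\rho_i)\le p\sum_i\operatorname{Var}(h,\rho_i).$$

Theorem 1 of [5] says that if the covariance of a Gaussian vector $(X_1,\dots,X_n)$ is at most $p$ times its block diagonal part, then $\mathbb E\prod F_i(X_i)\le\prod\|F_i(X_i)\|_p$ for all $F_i\ge0$. The lemma follows by martingale approximation. ∎

**Lemma 2.3.** *Let $\Omega\subset\mathbb H$ be the complement of finitely many arcs attached to the boundary. Let $X$ be a GFF on $\Omega$ plus a harmonic function with values in $[0,2\lambda]$ and piecewise constant boundary data. Let $x\in\mathbb R$, $s>0$ and $R\ge8$. There is a law $\nu$, depending only on the domain and the boundary data outside $B(x,s)$, with the following properties.*

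1. *Given $X$ in $B(x,2s)$, the conditional law of $X$ outside $B(x,Rs)$ is within $C/R$ of $\nu$ in expected total variation.*
2. *For each $a>0$ there is $c(a)>0$ such that an event determined outside $B(x,Rs)$, of probability at least $a$ for one of $X$ and $\nu$, has probability at least $c(a)$ for the other.*

*Proof.* Let $\Omega'=\Omega\setminus B(x,2s)$. Let $\nu$ be the law of a GFF on $\Omega'$ with the given data on $\partial\Omega$ and zero data on the circle. By the Markov property, on $\Omega'$ the field $X$ is a sample from $\nu$ plus an independent harmonic function $w$, which vanishes on $\partial\Omega$.

Let $|z-x|\ge4s$. Brownian motion from $z$ hits $B(x,2s)$ before $\mathbb R$ with probability at most $Cs/|z-x|$. The Green function of $\mathbb H$ from $z$ to this disc obeys the same bound. So both $(\mathbb Ew(z))^2$ and $\operatorname{Var}w(z)$ are at most $Cs^2/|z-x|^2$.

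Let $\zeta$ be a radial cutoff, equal to zero on $B(x,Rs/2)$ and to one outside $B(x,Rs)$. Then
$$\mathbb E\|\nabla(\zeta w)\|_2^2=\mathbb E\int w^2|\nabla\zeta|^2\le C/R^2 .$$
Both assertions follow from the Cameron–Martin bounds and Markov's inequality. ∎

## 3. Preliminaries for level lines

It is convenient to add $\lambda$ to the boundary values. So the boundary is divided into a *low* arc and a *high* arc, and $v$ is the bounded harmonic function equal to $0$ on the first and $2\lambda$ on the second. The *standard setting* is $\mathbb H$ with low arc $\mathbb R_+$.

### 3.1. Known results

**(L1) The level line** [19, 20]. There is a simple curve $\gamma$, determined by $h$, that is an $\mathrm{SLE}_4$ between the endpoints of the arcs. Given $\gamma$, the field $h+v$ consists of independent GFFs in the two complementary components. The boundary value is $0$ in the *low component* and $2\lambda$ in the other. Given $\gamma$ up to a stopping time, the field in the slit domain has boundary values $0$ and $2\lambda$ on its two arcs, and the rest of $\gamma$ is its level line. Starting from the other endpoint gives the same curve.

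**(L2) Boundary estimates** [2, 16]. In the standard setting, for $\rho\le1/3$, $t>0$ and $y\in\mathbb R\setminus\{0,1\}$,
$$c\rho\le\mathbb P[\gamma\text{ meets }B(1,\rho)]\le C\rho,$$
$$\mathbb P[\gamma\text{ meets }B(1,\rho)\text{ and }B(y,t)]\le\frac{C\rho t}{\operatorname{dist}(y,\{0,1\})}.$$

**(L3) Two-valued sets** [4]. For $0<a<2\lambda$ there is a local set given which $h$ is, in each complementary component, a GFF with constant boundary value $-a$ or $2\lambda-a$. The components are simply connected. The component of a fixed point $z$ has value $-a$ with probability $1-a/(2\lambda)$. The expected decrease in the logarithm of the conformal radius at $z$ is $2\pi a(2\lambda-a)$.

For the last two results, identify $\mathbb H$ conformally with a regular hexagon of the triangular lattice, with the endpoints of the arcs at midpoints of edges. Refine the lattice by the factor $3^{-n}$. Let $h_n$ be the Dirichlet-orthogonal projection of $h$ onto the functions that are affine on each triangle. It is a discrete GFF. Let $v_n$ be the discrete harmonic version of $v$, interpolated in the same way. It converges to $v$ on compact subsets.

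**(L4) Lattice level lines** [18, 19]. The line $\gamma_n$ between the two endpoints on which $h_n+v_n=\lambda$ converges to $\gamma$ in probability, uniformly modulo parametrization.

**(L5) Lattice excursions** [3, 10]. For $M>0$ there is a coupling in which $\{h_n+M>0\}$ contains a Poisson process of boundary-to-boundary random walk excursions. Its intensity is $M^2/2$ times the excursion measure.

We record two consequences.

**Lemma 3.1.** *Let $\alpha>0$.*

1. *Fix a path in $\mathbb H$ and a precision. For some $M$ and all large $n$, with probability at least $1-\alpha$, each of $\{h_n>-M\}$ and $\{h_n<M\}$ contains a path following it to that precision.*
2. *Fix a small half-disc centered on the low arc. For some $\theta>0$ and all large $n$, with probability at least $1-\alpha$, the set $\{h_n+v_n<\lambda\}$ joins $\mathbb R$ to height $\theta$ inside the half-disc. The same holds on the high arc for $\{h_n+v_n>\lambda\}$.*

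*Proof.* By Donsker's theorem, the mass of excursions having a piece that follows the path is bounded below. So (1) follows from (L5) and symmetry.

For (2), shrink the low arc so that one of its endpoints lies in the half-disc. This increases $v_n$. Hence $h_n+v_n<\lambda$ on the level line for the new boundary data. By (L4) this line converges to a simple curve entering $\mathbb H$ inside the half-disc. The high arc is treated symmetrically. ∎

### 3.2. Exploring from both ends

Work in $\mathbb H$. Let $x$ lie on the low arc, at distance more than $s$ from the high arc. Suppose that $\gamma$ enters the interior of $B(x,s)$. Reveal $\gamma$ from each end until it first hits this disc.

Let $\mathcal F$ be the σ-field of the two revealed strands, $\Omega$ their complement, and $\gamma^\circ$ the remaining part of $\gamma$. Let $\psi:\mathbb H\to\Omega$ be the conformal map that takes $\mathbb R_+$ onto the new low arc and $1$ to $x$. By (L1), conditionally on $\mathcal F$, pulling back by $\psi$ gives the standard setting.

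The last estimate below is a version of the escape estimates of Field and Lawler [6].

**Lemma 3.2.** *Let $r\le s/100$ and $\rho=r/|\psi'(1)|$.*

1. *We have $\rho\le4r/s$ and $\psi^{-1}(B(x,cs))\subset B(1,1/10)$. The preimage of $B(x,r)$ lies between the half-discs about $1$ of radii $\rho/2$ and $2\rho$.*
2. *For compact $Q\subset\mathbb H$, we have $\psi(Q)\subset B(x,C_Qs)$.*
3. *We have $c\rho\le\mathbb P[\gamma^\circ\text{ meets }B(x,r)\mid\mathcal F]\le C\rho$, and for $R\ge1$,*
$$\mathbb P[\gamma^\circ\text{ meets }B(x,r)\text{ and leaves }B(x,Rs)\mid\mathcal F]\le C\rho/R .$$

*Proof.* By reflection, $\psi^{-1}$ is univalent in the interior of $B(x,s)$, where it omits $0$. Koebe's theorems give (1). Together with (L2), this gives the first part of (3).

The points $0,1,\infty$ divide $\mathbb R$ into three arcs. Every path in $\Omega$ between the images of two different arcs meets $B(x,s)$. Each arc has harmonic measure at least $c_Q$ from a point $z\in Q$. So Brownian motion from $\psi(z)$ hits $B(x,s)$ before $\mathbb R$ with probability at least $c_Q$. This gives (2).

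For the last estimate we may take $R$ large. Let $\sigma_j$ be the preimages of the arcs of $\Omega\cap\partial B(x,Rs)$. Let $y_j$ be an endpoint of $\sigma_j$, and put
$$t_j=\operatorname{diam}\sigma_j,\qquad d_j=\operatorname{dist}(y_j,\{0,1\}),\qquad I_j=(y_j-2t_j,y_j+2t_j).$$
Call a Brownian excursion in $\mathbb H$ *long* if it meets some $\sigma_j$ and its ends lie on two different arcs. Its image crosses the half-annulus with radii $s$ and $Rs$. By conformal invariance and a last-exit decomposition, the mass of long excursions is at most a constant times the excursion measure between the two semicircles. This is at most $C/R$.

Suppose $t_j\le d_j/100$. Excursions from the two arcs not containing $y_j$ hit $\sigma_j$ with mass at least $ct_j/d_j$, by the Beurling estimate. They then end in $I_j$ with probability at least $c$. The same bound, applied to a subarc of diameter $d_j/100$, shows that $t_j\le d_j/100$ for all $j$ when $R$ is large.

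From any finite family of the $I_j$, choose disjoint intervals whose triples cover the family. For the chosen indices, $\sum t_j/d_j\le C/R$, and the discs $B(y_j,6t_j)$ cover all crosscuts of the family. Apply (L2) to these discs, and let the family increase. ∎

## 4. Crossings at large heights

**Proposition 4.1.** *For every $\alpha>0$ there is $M$ such that the following holds. Let $h$ be a GFF on a simply connected domain $U\ne\mathbb C$, let $z\in U$, and let $\ell=\operatorname{dist}(z,\partial U)/100$. Then*
$$\limsup_{\Lambda\to\infty}\mathbb P\big[\{S_\Lambda h\ge M\}\text{ crosses }\{w:\ell\le|w-z|\le2\ell\}\big]\le\alpha .$$

Rescale so that $z=0$ and $\ell=1$, and write $S$ for the rescaled operator. In this section $\Lambda$ is large depending on $\ell$, and all constants are universal.

### 4.1. A stationary field

Let $\phi\ge0$ be smooth, radial and supported in $B(0,1)$, with $\int_0^\infty t\hat\phi(t\xi)^2dt=|\xi|^{-2}$. With $W$ a white noise on $\mathbb C\times(0,\infty)$, let
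$$G_j(z)=\int_{2^{-j-1}}^{2^{-j}}\int_{\mathbb C}t^{-3/2}\phi\big((z-w)/t\big)\,W(dw,dt).$$
Modulo constants, $\sum_{j\in\mathbb Z}G_j$ is the whole-plane GFF, and $\sum_{j<0}G_j$ is smooth. Use the Markov property on $B(0,10)$ for this field and for $h$. We can then couple the fields so that $h-\sum_{j\ge0}G_j$ is smooth there. Its supremum on $B(0,3)$ is tight uniformly in $U$, by Koebe's bound on the conformal radius.

Let $J=\lfloor\frac14\log_2\Lambda\rfloor$, and set
$$F_j=G_j\quad(j<J),\qquad F_J=S\sum_{j\ge J}G_j,\qquad X_i=\sum_{j=i}^JF_j,\qquad X=X_0 .$$
Since $\hat\phi$ decays rapidly, $X-S\sum_{j\ge0}G_j\to0$ locally uniformly in probability. So it suffices to prove Proposition 4.1 for $X$.

The $F_j$ are independent, and $F_j(z)$ uses only noise within distance $2^{1-j}$ of $z$. Its standard deviation $\sigma_j$ is constant for $j<J$, and $\sigma_J\le C\sqrt J$. By a *circuit* in an annulus we mean a compact connected set that meets every crossing of the annulus.

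**Claim 4.2.** *There is $i_0$ such that, for $i\le J-i_0$ and every annulus with ratio of radii $2$, the set $\{X_i\ge0\}$ contains a circuit with probability at least $c$.*

*Proof.* The spectral density of $F_J$ is radial and lies between $0$ and $C|\xi|^{-2}$. The Bessel function $J_0(t)$ is positive on $[0,1]$ and is $O(t^{-1/2})$. So the covariance of $F_J$ is at least $-C$. It vanishes beyond distance $2^{2-J}$. Each other $F_j$ has nonnegative covariance, which is at least $c$ within distance $c2^{-j}$. For large $i_0$, therefore, $X_i$ has nonnegative covariance.

On a fine square lattice, declare an edge open if $X_i$ is positive at its midpoint. This percolation is associated, self-dual and invariant under the lattice symmetries. By self-duality, rectangles are crossed the short way with probability at least $1/2$.

Köhler-Schindler and Tassion [9] prove that, for every invariant associated percolation, the probability of crossing a rectangle the long way is bounded below in terms of the short crossing probability and the aspect ratio only. Association then gives circuits with probability at least $c$. Let the mesh tend to zero. ∎

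**Claim 4.3.** *For every constant $C_1$, all $j\le J$ and all $b\in\mathbb R$,*
$$\mathbb P\big[\{X=b\}\text{ joins }B(0,C_12^{-j})\text{ to }\partial B(0,2^{-j/2})\big]\le Ce^{-c\sqrt j},$$
*where $C$ depends on $C_1$.*

*Proof.* We may take $j$ large. Put $m=\lfloor\sqrt j\rfloor$ and $i_n=\lceil j/2\rceil+2nm$ for $1\le n\le m/10$. Let $A_n$ be the annulus with radii $2^{-i_n-m}$ and $2^{1-i_n-m}$.

The field $X-X_{i_n}-b$ has variance at least $c$ at the origin. Its expected oscillation on the outer disc of $A_n$ is at most $C2^{-m}$. So it has constant sign on this disc, except with probability $C2^{-m/2}$.

Call step $n$ successful if $A_n$ contains a circuit on which $X_{i_n}$ vanishes or has the sign of $(X-X_{i_n})(0)-b$. The noise that determines $X_{i_n}$ on $A_n$ is disjoint from the noise that determines this sign and the earlier steps. By Claim 4.2, each step succeeds with conditional probability at least $c$.

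A successful step with constant sign gives a circuit on which $X\ne b$. The probability in the claim is thus at most $(1-c)^{\lfloor m/10\rfloor}+Cm2^{-m/2}$. ∎

### 4.2. Proof of Proposition 4.1

Let $A=\{1\le|z|\le2\}$, and define
$$T^+=\max\{b:\{X\ge b\}\text{ crosses }A\},\qquad T^-=\min\{b:\{X\le b\}\text{ crosses }A\}.$$
By planar duality, the event $E_b$ that $\{X=b\}$ crosses $A$ is the event $\{T^-\le b\le T^+\}$. By Claim 4.2, $\mathbb P[E_b]\le1-c$ for $b\ne0$.

Split the noise of $F_j$ into square cells of side $2^{-j}$. Only finitely many cells affect $A$. The OSSS inequality [14], valid on any finite product of probability spaces, states that
$$\operatorname{Var}\mathbf 1_{E_b}\le\sum_q\delta_q\operatorname{Inf}_q(b).$$
Here $\delta_q$ is the probability that a given randomized algorithm determining $E_b$ queries the cell $q$. The influence $\operatorname{Inf}_q(b)$ is the probability that resampling $q$ changes $\mathbf 1_{E_b}$.

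Choose a circle with radius uniform in $[1,2]$. Reveal $X$ on squares of side $2^{-J}$, first along the circle, and then along the components of $\{X=b\}\cap A$ that meet it. This determines $E_b$. A cell of scale $j$ is within $C2^{-j/2}$ of the circle with probability at most $C2^{-j/2}$. Otherwise, it is queried only on a translate of the event in Claim 4.3. Hence $\delta_q\le Ce^{-c\sqrt j}$, uniformly in $b$.

Next, $\int\operatorname{Inf}_q(b)\,db\le\mathbb E|\Delta_qT^+|+\mathbb E|\Delta_qT^-|$, where $\Delta_q$ denotes the change caused by resampling $q$. We claim that for $T=T^\pm$,
$$\sum_{q\text{ of scale }j}\mathbb E|\Delta_qT|\le C\sigma_j. \tag{4.1}$$
The function $T$ is $1$-Lipschitz in the supremum norm. By approximation, we may assume that it is a smooth function of finitely many values of $X$, with $\sum_z|\partial_zT|\le1$. Let $Y$ be the contribution of $q$ to $X$, and let $Y'$ be an independent copy. Interpolating along $Y\cos\theta+Y'\sin\theta$ gives
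$$\mathbb E|\Delta_qT|\le\frac\pi2\,\sigma_j\,\mathbb E\sum_{z:\operatorname{dist}(z,q)\le2^{1-j}}|\partial_zT| .$$
These neighborhoods of the cells have bounded overlap, which proves (4.1).

Integrating the OSSS inequality over $b$, we obtain
$$\mathbb E(T^+-T^-)_+\le C\sum_{j\le J}\sigma_je^{-c\sqrt j}\le C .$$

Let $T_k^\pm$ be the corresponding heights for the annulus $A+3k/2$. For $b<T^-_k$, this annulus contains a circuit on which $X>b$, and every such circuit crosses the next annulus. So $T^+_{k+1}\ge T^-_k$, and $\mathbb E(T^+_0-T^+_{10})_+\le C$. The variables $T_0^+$ and $T_{10}^+$ are independent, and $\mathbb P[T^+_{10}\le0]\ge c$ by Claim 4.2. Therefore $\mathbb P[T^+_0\ge M]\le C/M$. ∎

## 5. From large heights to $\lambda$

### 5.1. Proof of Lemma 1.2

Say that $(\mathrm A_b)$ holds if the conclusion of Lemma 1.2, with $b$ in place of $\lambda-\eta$, holds for all $U$, $K$ and $\alpha$. We will apply $(\mathrm A_b)$ in random domains, by conditioning on the domain and using Fatou's lemma.

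Let $\varphi:\mathbb H\to U$ be conformal and let $h$ be a GFF on $\mathbb H$. Put
$$f=\big(S_\Lambda(h\circ\varphi^{-1})\big)\circ\varphi .$$
For large $\Lambda$, the values of $f$ on a compact set depend only on $h$ in an arbitrarily small neighborhood of that set. Define
$$\pi_b(r,\delta)=\sup_\varphi\limsup_{\Lambda\to\infty}\mathbb P\big[\{f\ge b\}\cap\{\operatorname{Im}z\ge\delta\}\text{ crosses }\{r\le|z|\le1\}\big].$$
We call such a crossing an *arm*. Because of the supremum over $\varphi$, the same quantity bounds the probabilities of translated and rescaled arms.

We use two propositions.

**Proposition 5.1.** *For every sufficiently large $L$ there is $\delta_L>0$ such that, for every $b$, the inequality*
$$\pi_b(e^{-L},\delta_L)\le\kappa_L:=\exp(-L-L^{2/5}) \tag{5.1}$$
*implies $(\mathrm A_b)$.*

**Proposition 5.2.** *For every $\varepsilon>0$ there are $c,C>0$ such that, if $b\ge\lambda+\varepsilon$ and $(\mathrm A_b)$ holds, then*
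$$\pi_b(e^{-L},\delta)\le C\exp(-L-c\sqrt L)\qquad\text{for all }L\ge1,\ \delta>0 .$$

We first deduce Lemma 1.2 from them. Fix $\varepsilon>0$, and fix $L$ so large that Proposition 5.1 applies and the bound in Proposition 5.2 is at most $\kappa_L/2$.

The event in (5.1) concerns a fixed compact subset of $\mathbb H$. By Koebe's theorem, its image under any $\varphi$ is covered by a bounded number of the discs $B(z,\ell)$ of Proposition 4.1. An arm has hyperbolic diameter at least $L$, so it crosses the annulus around one of these discs. Thus (5.1), and hence $(\mathrm A_b)$, holds for large $b$.

Now suppose that $b\ge\lambda+\varepsilon$ and $(\mathrm A_b)$ holds. Shift $h$ by $\eta$ times a fixed smooth function equal to one near the compact set. The Cameron–Martin bound gives
$$\pi_{b-\eta}(e^{-L},\delta_L)\le\pi_b(e^{-L},\delta_L)+C_L\eta\le\kappa_L/2+C_L\eta .$$
So $(\mathrm A_{b-\eta})$ holds for some $\eta>0$ that does not depend on $b$. After finitely many steps we obtain $(\mathrm A_{\lambda+\varepsilon})$.

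Finally, let $U,K,\alpha$ be as in the lemma. Apply (L3) with $a=2\eta$, and let $O$ be the component of a fixed point. As $\eta\to0$, the conformal radius of $O$ tends to that of $U$ in probability. So for small $\eta$, with probability at least $1-\alpha/2$, the domain $O$ contains $K$ and has boundary value $-2\eta$.

On this event, height $\lambda-\eta$ for $h$ is height $\lambda+\eta$ for the zero-boundary field in $O$. Apply $(\mathrm A_{\lambda+\eta})$ in $O$, with error $\alpha/4$. Then choose a deterministic $K'\subset U$ whose interior contains the resulting compact set, except with probability $\alpha/4$. ∎

### 5.2. Proof of Proposition 5.1

In this proof $t$, $\delta$, $\delta'$ and $\delta_L$ are negative powers of two. Let $\mathrm H(t)$ be the statement $\pi_b(e^{-L},t)\le2\kappa_L$.

Assume $\mathrm H(2t)$. Consider arms at heights at least $t$, centered at $x\in\mathbb R$, from radius $3t$ to radius $1/8$. Put $g=L^{1/3}$. Between these radii we can fit
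$$n\ge\frac{\log(1/t)}{L+2g}-C$$
half-annuli of ratio $e^L$, separated by gaps of ratio $e^{2g}$. After rescaling, each has height cutoff at least $2t$. By Lemma 2.2, the upper limit of the probability of such an arm is at most
$$(2\kappa_L)^{n/(1+CL^{-2/3})}\le e^{-n(L+2g+1)}\le C_Lt^{1+c_L}, \tag{5.2}$$
provided $L$ is large.

Let $E(\delta',\delta)$ be the event that $\{f\ge b\}\cap B(0,2)$ contains a compact connected set of diameter at least $1/2$ whose lowest point has height in $[\delta',\delta]$. If that height is in $[t,2t)$, the set contains an arm as above, centered at one of $C/t$ fixed points. Summing (5.2), we see that $\mathrm H(2\delta')$ implies
$$\limsup_{\Lambda\to\infty}\mathbb P[E(\delta',\delta)]\le C_L\delta^{c_L}. \tag{5.3}$$

Choose $\delta_L$ so that the right side of (5.3) is at most $\kappa_L$ for $\delta=\delta_L$. An arm counted by $\pi_b(e^{-L},\delta')$ either stays above height $\delta_L$ or realizes $E(\delta',\delta_L)$. So (5.1) and $\mathrm H(2\delta')$ imply $\mathrm H(\delta')$. By induction, (5.3) holds for all $\delta'\le\delta$.

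Given $K\subset U$, choose finitely many maps $\varphi_i$ such that $\varphi_i(B(0,2)\cap\mathbb H)$ misses $K$ and the images of $(-1,1)$ cover the prime ends of $U$. Choose $K'$ so that $\partial K'$ lies in the union of the sets $\varphi_i([-1,1]\times(0,\delta])$. A connection from $K$ to $\partial K'$ inside $K'$ realizes $E(\delta',\delta)$ in one of these charts, with $\delta'>0$ depending on $K'$. Taking $\delta$ small gives $(\mathrm A_b)$. ∎

### 5.3. Closing a gap

Work in the standard setting. A *gate* consists of a closed rectangle $Q\subset\mathbb H$ and two disjoint polygonal arcs, called its *walls*, all contained in $\{1/10<|z-1|<1/2\}$. The walls contain two opposite sides of $Q$, and they end on $\mathbb R$, one on each side of $1$.

Say that the gate is *closed* if $\gamma$ avoids the walls and $\{f+v<b\}$ crosses $Q$ from one wall to the other. In that case the walls and the crossing separate $1$ from $\infty$ in $\mathbb H$. The curve $\gamma$ may still pass through $Q$.

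**Lemma 5.3.** *For every $\varepsilon>0$ there are two gates and $c,\rho_0>0$ with the following property. Let $\mathcal T$ be the event that one of the gates is closed. For all $b\ge\lambda+\varepsilon$, all $\varphi$ and all $\rho\le\rho_0$,*
$$\liminf_{\Lambda\to\infty}\mathbb P[\mathcal T,\ \gamma\text{ meets }B(1,\rho)]\ge c\rho .$$

*Proof.* We may take $b=\lambda+\varepsilon$.

*Step 1: two crossings that disagree.* For $|t|\le1/2$, let $Q_t$ be the rectangle centered at $1+i/4$ with width $(1+t)/100$ and height $(1-t)/100$. Let $V_n(t)$ be the largest $a$ such that $\{h_n\ge a\}$ crosses $Q_t$ vertically. Define $H_n(t)$ in the same way for horizontal crossings. Then $V_n(t)$ increases with $t$. By duality and symmetry, $H_n(t)$ has the law of $-V_n(t)$.

By Lemma 3.1(1), the variables $V_n(t)$ are tight. So some interval of length $\varepsilon/4$, in a bounded range, carries probability bounded below. Shift $h$ by a piecewise affine function that is constant on the rectangles. By (2.2),
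$$\mathbb P[|V_n(t)|<\varepsilon/4]\ge2c_0$$
for all $t$ and all large $n$, with $c_0>0$. Equivalently,
$$\mathbb P[V_n(t)>-\varepsilon/4]+\mathbb P[H_n(t)>-\varepsilon/4]\ge1+2c_0 .$$
Both terms are monotone in $t$. By the pigeonhole principle, a fine enough finite grid has consecutive points $t_-<t_0<t_+$ such that, along a subsequence of $n$,
$$\mathbb P[V_n(t_-)>-\varepsilon/4]+\mathbb P[H_n(t_+)>-\varepsilon/4]\ge1+c_0 .$$

Let $Q=Q_{t_0}$. The field $f$ is continuous and symmetric in law. So the probabilities that $\{f\le0\}$ crosses $Q$ horizontally and vertically add up to at least one. It follows that one of these two events has probability at least $c_0/2$:

* $\{f\le0\}$ crosses $Q$ horizontally, and $\{h_n>-\varepsilon/4\}$ crosses $Q'=Q_{t_-}$ vertically.
* $\{f\le0\}$ crosses $Q$ vertically, and $\{h_n>-\varepsilon/4\}$ crosses $Q'=Q_{t_+}$ horizontally.

In each case $Q\cup Q'$ has the shape of a cross. For each case choose a gate with rectangle $Q$, whose walls miss $Q'$ and contain the sides joined by $\{f\le0\}$. Choose it so that one end of $Q'$ is inside the region enclosed by the gate and the other end is outside. These choices do not depend on $\varphi$ or $\Lambda$.

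*Step 2: leading $\gamma$ through the gate.* Fix a small $s>0$. We show that
$$\liminf_{\Lambda\to\infty}\mathbb P[\mathcal T,\ \gamma\text{ meets }B(1,s/2)]\ge c_1, \tag{5.4}$$
with $c_1>0$ independent of $\varphi$. The argument is the same in both cases of Step 1.

We prescribe two kinds of routes.

* The *low routes* are two crosscuts with ends on $\mathbb R_+$, one surrounding each wall. They are so close to the walls that they miss $Q'$.
* The *high routes* lead from $\mathbb R_-$ to the outer end of $Q'$, and from the inner end to $B(1,s/4)$. They miss $Q$ and the low routes. Each passes across its end of $Q'$, so that it meets every lengthwise crossing of $Q'$.

Near each of the five points where a route meets $\mathbb R$, apply Lemma 3.1(2) in a small half-disc. Along the rest of the routes, apply Lemma 3.1(1), using $\{h_n<M\}$ on the low routes and $\{h_n>-M\}$ on the high ones. To attach these pieces to one another, add a horizontal segment across each half-disc at height $\theta/2$. For suitable $\theta$ and $M$, all these paths exist except with probability $c_0/4$.

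Choose a compactly supported function $g$, piecewise affine on a fixed refinement of the lattice, such that:

* $g=-(M+3\lambda)$ along the compact parts of the low routes, and $g\le0$ in their half-discs;
* $g=M+3\lambda$ along the compact parts of the high routes, and $g\ge0$ in their half-disc;
* $v+g>\lambda+\varepsilon/3$ on $Q'$, and $v+g<\lambda+2\varepsilon/3$ on $Q$.

For large $M$ these conditions are compatible. For large $n$, we have $(h+g)_n=h_n+g$.

With probability at least $c_0/4$, the event of Step 1 occurs and all the paths exist. Consider the field $h+g$ on this event. Its lattice field is below $\lambda$ on two crosscuts surrounding the walls. It is above $\lambda$ on a connected set from $\mathbb R_-$ to $B(1,s/3)$. So its lattice level line stays a fixed distance from the walls and meets $B(1,s/3)$. For large $\Lambda$, its smoothed field plus $v$ is below $b$ on a crossing of $Q$ between the walls.

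The law of $h+g$ is equivalent to that of $h$, so (L4) applies to it. Let $n\to\infty$ with $\Lambda$ fixed, and remove the shift using (2.2). This proves (5.4).

*Step 3: reaching a small disc.* By Lemma 3.2(3), we can fix $R$ so large that, given that $\gamma^\circ$ meets the smaller disc, it stays in $B(1,Rs)$ with conditional probability at least $1/2$. Fix $s<1/(100R)$, and explore from both ends up to $B(1,s)$.

Define $\mathcal T'\supset\mathcal T$ by requiring only the revealed strands to avoid the walls. By (5.4), for large $\Lambda$ there is an event in $\mathcal F$, of probability at least $c_1/8$, on which
$$\mathbb P[\mathcal T'\mid\mathcal F]\ge c_1/4\qquad\text{and}\qquad|\psi'(1)|\le C .$$
On this event, $\gamma^\circ$ meets $B(1,\rho)$ and stays in $B(1,Rs)$ with conditional probability at least $c\rho$.

For such $\gamma$, the events $\mathcal T$ and $\mathcal T'$ agree. Moreover, the fields conditioned on $\mathcal F$ and on $\gamma$ have the same domain and boundary data outside $B(1,Rs)$. Two applications of Lemma 2.3(2) give $\mathbb P[\mathcal T\mid\gamma]\ge c$. ∎

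### 5.4. Proof of Proposition 5.2

We may take $L$ large. Put $r=e^{-L}$, fix $\varphi$ and $\delta$, and let $E$ be the arm event defining $\pi_b(r,\delta)$. Below, $o(1)$ refers to $\Lambda\to\infty$ with everything else fixed.

Take the low arc to be $(-1/4,1/4)$. Let $\gamma$ be the level line and $O$ the low component. Since $v\ge0$, on $E$ the set $\{f+v\ge b\}$ also contains an arm.

**Claim 5.4.** *We have $c\,\mathbb P[E]\le\mathbb P[E,\ \gamma\subset B(0,9/10)]+o(1)$.*

*Proof.* The event $B_n$ that $\gamma_n$ avoids $\{|z|\ge3/4\}$ is increasing in the vertex values of $h_n$. By (L4), it has probability at least $c$ for large $n$.

The covariance of an interior vertex value with $h(z)$ is the interpolated discrete Green function. This function is locally in $H^{5/4}$, and it is strictly positive on the compact set relevant to $E$. So for fixed $n$ and large $\Lambda$, every interior vertex value has positive covariance with every relevant value of $f$. Association gives $\mathbb P[E\cap B_n]\ge c\,\mathbb P[E]$. Let $\Lambda\to\infty$ and then $n\to\infty$, using (L4). ∎

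Let $H$ be the event that $\gamma$ meets $B(0,r)$, so that $\mathbb P[H]\le Cr$. Put
$$m=\sqrt L,\qquad N=\lfloor m/4\rfloor,\qquad s_k=e^{-3km}\quad(1\le k\le N).$$
Let $\mathcal F_k$, $\psi_k$ and $\gamma_k^\circ$ come from exploring both ends up to $B(0,s_k)$. Let $\mathcal T_k$ be the event of Lemma 5.3 in the coordinates $\psi_k$.

**Claim 5.5.** *Except on an event of probability $o(1)$, the event $E\cap\{\gamma\subset B(0,9/10)\}$ implies that $H$ occurs and no $\mathcal T_k$ occurs.*

*Proof.* The outer end of the arm lies outside $O$. Given $\gamma$, the field $h+v$ has zero boundary values in $O$. By $(\mathrm A_b)$, the probability that the arm meets a compact set $K\subset O$, determined by $\gamma$, is $o(1)$. If $H$ fails, take $K=B(0,r)\cap\{\operatorname{Im}z\ge\delta\}$.

Suppose that $H$ and $\mathcal T_k$ occur, and work in the coordinates $\psi_k$. Choose $d>0$ smaller than the heights of $Q$, of the part of the level line in $B(1,1/2)$, and of the possible inner ends of the arm. Let $K$ be the image under $\psi_k$ of the walls above height $d$, together with the segment $B(1,1/2)\cap\{\operatorname{Im}z=d\}$. This is a compact subset of $O$, and there are at most $2N$ choices for it given $\gamma$.

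Together with the crossing of the closed gate, $K$ encloses the inner end of the arm. Both sets lie in the open unit disc, by Lemma 3.2(2). The arm cannot meet the crossing, on which $f+v<b$. So it meets $K$. ∎

It remains to bound $a_{N+1}$, where
$$a_k=\mathbb E[Y_k\mathbf 1_H],\qquad Y_k=\mathbf 1\{\text{no }\mathcal T_j\text{ with }j<k\text{ occurs}\}.$$
Apply Lemma 5.3 with the map $\varphi\circ\psi_k$. Together with Lemma 3.2, it gives
$$\liminf_{\Lambda\to\infty}\mathbb P[H\cap\mathcal T_k\mid\mathcal F_k]\ge c\,\mathbb P[H\mid\mathcal F_k]. \tag{5.5}$$
Let $R_k$ be the event that $\gamma_k^\circ$ leaves $B(0,e^ms_k)$. By Lemma 3.2(3),
$$\mathbb P[H\cap R_k]\le Ce^{-m}r. \tag{5.6}$$

Define $Y_k'$ like $Y_k$, but test the walls only against the strands in $\mathcal F_k$. By Lemma 3.2(1), the earlier gates lie outside $B(0,ce^{3m}s_k)$. So $Y_k'=Y_k$ off $R_k$, and $Y'_k$ is determined by $\mathcal F_k$ and the field outside such a disc. On the other hand, given $\gamma$, the event $\mathcal T_k$ depends only on the field in $B(0,Cs_k)$.

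Apply Lemma 2.3(1) with radius $e^ms_k$, once given $\mathcal F_k$ and once given $\gamma$. Off $R_k$, the law $\nu$ is the same in both applications. Writing $y_k=\mathbb E[Y_k'\mid\mathcal F_k]$, we get, off $R_k$ and for large $\Lambda$,
$$\mathbb E[Y_k\mathbf 1_{\mathcal T_k}\mid\gamma]=y_k\,\mathbb P[\mathcal T_k\mid\gamma]+O(e^{-m}),\qquad\mathbb E[Y_k\mid\gamma]=y_k+O(e^{-m}).$$
Combining these with (5.5), (5.6) and dominated convergence,
$$\begin{aligned}a_k-a_{k+1}&\ge\mathbb E[y_k\mathbf 1_{H\cap\mathcal T_k}]-Ce^{-m}r-o(1)\\&\ge c\,\mathbb E[y_k\mathbf 1_H]-Ce^{-m}r-o(1)\\&\ge c\,a_k-Ce^{-m}r-o(1).\end{aligned}$$
Hence $a_{N+1}\le Cr\big((1-c)^N+e^{-m}\big)+o(1)$. With Claims 5.4 and 5.5, this proves the proposition. ∎

## 6. Convergence of the interface

Lemma 1.2 will confine $\Gamma_\Lambda$ to a neighborhood of $\gamma\cup\partial D$. We first show that it cannot travel along a straight piece of the boundary.

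### 6.1. Near the boundary

**Lemma 6.1.** *Let $h$ be a GFF on $\mathbb H$. There is $\eta>0$ such that for every bounded interval $I\subset\mathbb R$ of positive length,*
$$\lim_{t\to0}\limsup_{\Lambda\to\infty}\mathbb P\big[\{S_\Lambda h\ge\lambda-\eta\}\text{ crosses }I\times[0,t]\text{ horizontally}\big]=0 .$$

*Proof.* Write $f=S_\Lambda h$. Its covariance is $\Phi(|z-w|)-\Phi(|z-\bar w|)$, where
$$\Phi(r)=\frac1{2\pi}\int_0^\infty\chi_\Lambda(\mu)^2\big(J_0(\mu r)-1\big)\frac{d\mu}\mu .$$
Integration by parts gives
$$\Phi'(r)=\frac1{2\pi r}\int_0^\infty\big(1-J_0(\mu r)\big)(\chi_\Lambda^2)'(\mu)\,d\mu\le0 .$$
So $f$ has nonnegative covariance, and association applies.

Let $\ell\le1$ be a power of two. Call a set *$\ell$-clear* if it meets no connected subset of $\{f\ge\lambda-\eta\}$ of diameter greater than $C_0\ell$. Let $G(x,\ell)$ be the event that $[x-\ell,x+\ell]\times[\ell,2\ell]$ is $\ell$-clear.

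After rescaling by $\ell$, the multiplier of $f$ is $\chi_\Lambda(\mu/\ell)$. Its difference from $\chi_{\Lambda\ell}$ satisfies (2.1) with $\Lambda\ell$ in place of $\Lambda$. By Lemmas 1.2 and 2.1, we can therefore fix $\eta<\lambda/2$, $C_0$ and $M$ so that
$$\mathbb P[G(x,\ell)]\ge2^{-1/100}\qquad\text{for }M/\Lambda\le\ell\le1 .$$

Let $E(x,\ell)$ be the event that $[x-\ell,x+\ell]\times[0,\ell]$ has an $\ell$-clear vertical crossing, and let $p(\ell)$ be its probability. All these events are decreasing in $f$. For $n\ge1$ and $|x|\le2^{n-1}\ell$,
$$E(x,\ell)\cap\bigcap_{j=0}^{n-1}G(x,2^j\ell)\subset E(0,2^n\ell). \tag{6.1}$$
In particular,
$$p(2\ell)\ge2^{-1/100}p(\ell)\qquad\text{for }M/\Lambda\le\ell\le1/2. \tag{6.2}$$

The fields $f(\cdot/\Lambda)$ are tight in $C^1$ on bounded sets. So the segment $[0,2iM/\Lambda]$ splits into boundedly many pieces, on each of which $f<\lambda/2$ with probability at least $1/4$. By association, $p(\ell)\ge c$ at the first scale above $M/\Lambda$. By (6.2), for large $\Lambda$, we have $p(\ell)\ge\Lambda^{-1/100}$ at the first scale above $\Lambda^{-1/2}$.

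For $\ell\ge\Lambda^{-1/2}$, the event $E(x,\ell)$ is determined by $h$ in $B(x,C\ell)$. Writing $p=p(\ell)$, Lemma 2.3 gives
$$\mathbb P[E(x,\ell)\cap E(x',\ell)]\le p^2+C\ell/|x-x'|. \tag{6.3}$$
Take $x_i=i\ell p^{-2}$ for $1\le i\le\lceil1/p\rceil$, and let $2^n$ be the least power of two that is at least $8p^{-3}$. Assume that $2^n\ell\le1$. Let $Z$ count the points $x_i$ for which the left side of (6.1) occurs. Association gives $\mathbb EZ\ge2^{-n/100}$, and (6.3) gives $\mathbb EZ^2\le C$. By Cauchy–Schwarz,
$$p(2^n\ell)\ge cp^{3/50}\ge\sqrt p, \tag{6.4}$$
provided $p\le p_0$, where $p_0<1/16$ is a small constant.

Starting just above scale $\Lambda^{-1/2}$, apply (6.4) repeatedly until the probability exceeds $p_0$. Each application multiplies the scale by at most $p^{-4}$, so the total factor is at most $\Lambda^{8/100}$. At later scales, whenever the probability first drops to $p_0$ or below, it is at least $p_0/2$. By (6.4), it then exceeds $p_0$ again after a bounded number of doublings. With (6.2), this gives $p_1>0$ such that
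$$\liminf_{\Lambda\to\infty}p(t)\ge p_1$$
for every sufficiently small power of two $t$.

Now take points spaced $\sqrt t$ apart in the middle third of $I$. By (6.3) and Chebyshev's inequality, the probability that none of the events $E(x,t)$ occurs at these points tends to zero as $\Lambda\to\infty$ and then $t\to0$. Once $C_0t<|I|$, any one of these events prevents the horizontal crossing. ∎

### 6.2. Proof of Theorem 1.1

Condition on $\gamma$, and let $D_\pm$ be the component of $D\setminus\gamma$ adjacent to $\partial_\pm$. In $D_-$ we have $h+u=h_--\lambda$, where $h_-$ is a GFF on $D_-$. By Lemma 2.1, on the part of $\Gamma_\Lambda$ in any compact subset of $D_-$, the field $S_\Lambda h_-$ is uniformly close to $\lambda$, with probability tending to one.

The set $\Gamma_\Lambda$ is connected and contains $z_0$. So Lemma 1.2 shows that it misses any given compact subset of $D_-$, with conditional probability tending to one. By symmetry the same holds in $D_+$. Thus, for every $t>0$,
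$$\mathbb P\big[\Gamma_\Lambda\text{ lies within distance }t\text{ of }\gamma\cup\partial D\big]\to1. \tag{6.5}$$

Fix $\varepsilon>0$. Choose four disjoint segments of $\partial D$, one on each side of each $z_i$. Choose them within distance $\varepsilon/2$ of $z_i$, and in the interior of the straight pieces of the boundary.

Near each segment, the law of $h$ is absolutely continuous with respect to that of a half-plane GFF, and $u$ tends to $\lambda$ or $-\lambda$. Apply Lemmas 6.1 and 2.1 to $h$ or to $-h$. The probability that $\Gamma_\Lambda$ crosses lengthwise the rectangle of height $t$ over the middle half of one of these segments tends to zero, as $\Lambda\to\infty$ and then $t\to0$.

Removing the interiors of the four segments from $\gamma\cup\partial D$ leaves three disjoint compact connected sets. The one containing $\gamma$ is within distance $\varepsilon/2$ of $\gamma$. Suppose that $t$ is small, depending on $\gamma$, and that the event in (6.5) occurs. Then $\Gamma_\Lambda$ can reach the neighborhood of either of the other two sets only by crossing one of the four rectangles. It follows that
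$$\mathbb P[\Gamma_\Lambda\text{ lies within distance }\varepsilon\text{ of }\gamma]\to1 .$$

Hence every sequence of cutoffs tending to infinity has a subsequence along which, almost surely, all Hausdorff limit points of $\Gamma_\Lambda$ are contained in $\gamma$. Each limit point is connected and contains $z_0$ and $z_1$. Since $\gamma$ is a simple curve with these endpoints, each limit point equals $\gamma$. ∎
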